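\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\bar\partial}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title[A converse to Fefferman's theorem]{A converse to Fefferman's theorem and a type-degree estimate for the Bergman kernel in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smoothly bounded pseudoconvex domain in $\C^n$ is strongly pseudoconvex if its Bergman kernel has an expansion of Fefferman's form along the whole boundary. No finite type hypothesis is made. We also show, in every dimension, that the D'Angelo type of a finite type boundary is at most twice the local algebraic degree of the Bergman kernel. This bound is sharp and was previously known in dimension two. In particular, a smoothly bounded pseudoconvex domain with rational Bergman kernel is strongly pseudoconvex. Both results rest on a localization theorem for the jets of the Bergman kernel.
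\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to show that the form of Fefferman's expansion of the Bergman kernel characterizes strong pseudoconvexity. The second is to bound the type of the boundary by the algebraic degree of the kernel in every dimension. For both we use the strategy of Ebenfelt, Ganguly and Xiao \cite{EGX}: localize the kernel, and compare the exponents forced by the type with the exponents that the form of the kernel allows. In \cite{EGX} the exponents come from an asymptotic expansion that is special to dimension two. Here they come from the localization itself, applied to all derivatives of the kernel and to arbitrarily small domains.

Let $\Omega=\{\rho<0\}\subset\C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain with defining function $\rho$, and let $K_\Omega$ be its Bergman kernel on the diagonal. We say that $K_\Omega$ has a \emph{Fefferman expansion} at $\xi\in\partial\Omega$ if, near $\xi$,
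\begin{equation}\label{eq:fef}
K_\Omega=\frac{\phi}{(-\rho)^{N}}+\psi\log(-\rho)
\end{equation}
for some integer $N\ge0$ and some functions $\phi,\psi$ that are $C^\infty$ up to the boundary. Fefferman \cite{Fe} proved \eqref{eq:fef}, with $N=n+1$, on strongly pseudoconvex domains. By the localization theorem of Engli\v s \cite{En}, it holds at each strongly pseudoconvex point of any $\Omega$ as above. Ramadanov's conjecture \cite{Ra}, in its usual current form, says that a strongly pseudoconvex boundary in $\C^n$ is locally spherical when $\psi$ vanishes to infinite order. It is a theorem for $n=2$ \cite{Gr,BdM}.

At weakly pseudoconvex points the kernel is understood only in special classes. At a point of finite type $r$ in $\C^2$, it grows like $|\rho|^{-2-2/r}$ along the normal \cite{Ca89}, and Hsiao and Savale \cite{HS} gave a full expansion there. In higher dimensions there are results for h-extendible points \cite{BSY} and for certain domains with torus symmetry \cite{Ka}. In these classes fractional exponents can be computed, and they rule out \eqref{eq:fef}. To our knowledge, it was not known in general whether \eqref{eq:fef} forces strong pseudoconvexity, even for real-analytic domains in $\C^3$. Our first result answers this question. Let $W\subset\partial\Omega$ be the set of points at which the Levi form is degenerate, and let $\Sigma\subset\partial\Omega$ be the set of points at which $K_\Omega$ has no Fefferman expansion. Both sets are compact.

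\begin{theorem}\label{thm:converse}
Let $\Omega\subset\C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain.
\begin{enumerate}
\item[{\rm(i)}] $K_\Omega$ has a Fefferman expansion at every boundary point if and only if $\Omega$ is strongly pseudoconvex. More precisely, $\Sigma\subset W$, the two sets have the same polynomial hull, and $\Sigma$ contains every point of $W$ of finite type.
\item[{\rm(ii)}] If $n=2$, then $\rho^3K_\Omega\in C^\infty(\overline\Omega)$ if and only if $\partial\Omega$ is strongly pseudoconvex and locally spherical.
\end{enumerate}
\end{theorem}

We turn to algebraic kernels. Ebenfelt, Xiao and Xu \cite{EXX2}, continuing \cite{EXX1}, proved that a smoothly bounded pseudoconvex domain in $\C^2$ whose kernel is algebraic of degree $d$ has type at most $2d$. This was extended to two dimensional Stein spaces in \cite{EGX}. We call the kernel \emph{locally algebraic of degree at most $d$} at $\xi$ if, in a chart at $\xi$, it satisfies a relation $\sum_{i=0}^d p_iK_\Omega^i=0$ near $\xi$, where the $p_i$ are real-analytic at $\xi$ and not all identically zero. This includes the case of polynomial coefficients treated in those papers. We write $\Delta_1(\xi)$ for the D'Angelo $1$-type \cite{DA82}, and ``finite type'' means $\Delta_1<\infty$.

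\begin{theorem}\label{thm:degree}
Let $n\ge2$.
\begin{enumerate}
\item[{\rm(i)}] Let $\Omega$ be a precompact pseudoconvex domain with smooth, finite type boundary in an $n$-dimensional complex manifold, or in an $n$-dimensional normal Stein space with isolated singularities. If its Bergman kernel is locally algebraic of degree at most $d$ at $\xi\in\partial\Omega$, then $\Delta_1(\xi)\le 2d$.
\item[{\rm(ii)}] Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain whose Bergman kernel is algebraic of degree $d$. Then $\Delta_1\le2d$ on $\partial\Omega$. If the kernel is rational, then $\Omega$ is strongly pseudoconvex and its logarithmic term vanishes to infinite order.
\end{enumerate}
\end{theorem}

Some comments are in order. First, the bound $2d$ is attained for every $n$ and $d$. By D'Angelo's formula \cite{DA78}, the kernel of
\[
\{(z,w)\in\C^{n-1}\times\C:\ |z|^2+|w|^{2d}<1\}
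\]
is a rational function of $|z|^2$, $|w|^2$ and $(1-|z|^2)^{1/d}$, and the boundary has type $2d$ where $w=0$. Second, the proofs in \cite{EXX2,EGX} use the leading exponent of the kernel, which does not suffice for $n\ge3$. For instance, the kernel of $\{|z_1|^2+(|z_2|^2+|z_3|^2)^2<1\}$ grows like $|\rho|^{-3}$ along the normal at the type four point $(1,0,0)$. Third, the local statements need a hypothesis such as finite type: the bidisc has a rational kernel and Levi-flat faces. Fourth, we do not prove that a rational kernel characterizes the ball when $n\ge3$. Theorem \ref{thm:degree} reduces this to Ramadanov's conjecture in $\C^n$, which we do not address. For Stein spaces the corresponding statement about ball quotients is false \cite{EXX1,EGX}. Finally, a converse of a different kind, in terms of the squeezing function, was recently obtained by Qin \cite{Qi}.

The main tool is a localization result for Bergman's minimum integrals \cite{Be} of arbitrary order; see \cite{BZ} for related higher order kernels. For a point $a\in\Omega$ in a fixed chart and a multi-index $\alpha$, put
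\begin{equation}\label{eq:N}
N_\alpha(a)=\inf\bigl\{\|f\|^2:\ f\in A^2(\Omega),\ f(z)=(z-a)^\alpha+O(|z-a|^{|\alpha|+1})\bigr\}.
\end{equation}
Let $e_1,\dots,e_n$ be the multi-indices of length one. Let $P(W)$ be the closure of the holomorphic polynomials in $C(W)$. A point $\xi\in W$ is a \emph{peak point} for $P(W)$ if some $h\in P(W)$ has $h(\xi)=1$ and $|h|<1$ on $W\setminus\{\xi\}$.

\begin{theorem}\label{thm:jets}
Assume one of the following.
\begin{enumerate}
\item[{\rm(a)}] $\Omega$ is a precompact pseudoconvex domain with smooth, finite type boundary in a complex manifold, and $\xi\in\partial\Omega$.
\item[{\rm(b)}] $\Omega\subset\C^n$ is smoothly bounded and pseudoconvex, and $\xi\in\partial\Omega$ is of finite type.
\item[{\rm(c)}] $\Omega\subset\C^n$ is smoothly bounded and pseudoconvex, and $\xi\in W$ is a peak point for $P(W)$.
\end{enumerate}
Then, for every $\alpha$ and $j$, we have $0<N_\alpha(a)<\infty$ for $a\in\Omega$ near $\xi$, and
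\begin{equation}\label{eq:gain}
\lim_{a\to\xi}\frac{N_{\alpha+e_j}(a)}{N_\alpha(a)}=0 .
\end{equation}
\end{theorem}

Theorem \ref{thm:jets} gives no rate in \eqref{eq:gain}. However, if the derivatives of the kernel have expansions in powers of $t^{1/q}$ along a transversal line, then each quotient is asymptotic to a multiple of an integral power of $t^{1/q}$. It must therefore be $O(t^{1/q})$. Iterating this gain gives $\Delta_1(\xi)\le2q$.

Theorem \ref{thm:jets} is proved in Section \ref{sec:loc}, with one estimate deferred to Appendix \ref{app}. Section \ref{sec:exp} derives the bound on the type from it. Theorems \ref{thm:converse} and \ref{thm:degree} are proved in Sections \ref{sec:conv} and \ref{sec:deg}.

\section{Localization of the jets of the Bergman kernel}\label{sec:loc}

We begin with notation. On a complex manifold, $A^2(\Omega)$ is the space of square integrable holomorphic $(n,0)$ forms. We fix a chart $(U,z)$ at $\xi$ and identify a form $f\,dz$ on $\Omega\cap U$ with its coefficient $f$. The norm is normalized so that $\Omega\cap U$ contributes $\int_{\Omega\cap U}|f|^2dV$ to $\|f\|^2$, where $dV$ is Lebesgue measure. In the chart, $K_\Omega=\sum_i|f_i|^2$ for any orthonormal basis $\{f_i\}$. For domains in $\C^n$ these are the usual Bergman space and kernel. We write $\delta$ for the Euclidean distance to the boundary.

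For $a\in\Omega\cap U$ and $m\ge0$, consider the jet map
\[
J_a^mf=\Bigl(\frac{\partial^\alpha f(a)}{\alpha!}\Bigr)_{|\alpha|\le m}
\]
from $A^2(\Omega)$ to Euclidean space. Its Gram matrix is
\[
G^m_\Omega(a)=J_a^m(J_a^m)^*=\Bigl(\frac{\partial^\alpha\dbar^\beta K_\Omega(a)}{\alpha!\,\beta!}\Bigr)_{|\alpha|,|\beta|\le m}.
\]
The map $J^m_a$ is onto exactly when $G=G^m_\Omega(a)$ is positive definite. In that case the element of least norm with jet $x$ is $(J_a^m)^*G^{-1}x$. It is orthogonal to $\ker J_a^m$, and its squared norm is $\langle G^{-1}x,x\rangle$. In particular the infimum in \eqref{eq:N} is attained, and
\begin{equation}\label{eq:NG}
N_\alpha(a)=\bigl(G_\Omega^{|\alpha|}(a)^{-1}\bigr)_{\alpha\alpha}.
\end{equation}

We shall use the following known theorem. Case (b) is due to Engli\v s \cite[Proposition 1.2 and Theorem 4.2]{En}, and case (a) to Ebenfelt, Ganguly and Xiao \cite[Lemma 2.1 and Theorem 3]{EGX}. A version for unbounded domains is given in \cite{HHL}.

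\begin{theorem}[\cite{En,EGX}]\label{thm:known}
Let $\Omega$ and $\xi$ be as in case {\rm(a)} or {\rm(b)} of Theorem \ref{thm:jets}. For every small $r>0$ there is a smoothly bounded pseudoconvex domain $D\subset\Omega\cap B(\xi,r)$ which coincides with $\Omega$ near $\xi$, and for which $K_\Omega-K_D$ is $C^\infty$ up to the boundary near $\xi$.
\end{theorem}

The next lemma shows that a smooth error is negligible for jets of every order. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:green}
Let $D\subset\C^n$ be a smoothly bounded pseudoconvex domain and let $m\ge0$. There are constants $C,c>0$ such that the following hold for all $a\in D$ sufficiently close to $\partial D$.
\begin{enumerate}
\item[{\rm(i)}] For every $f\in A^2(D)$ there is $F\in A^2(D)$ with $J^m_aF=J^m_af$ and
\[
\|F\|^2\le C\int_{\{\delta\le\delta(a)^{1/2}\}}|f|^2\,dV .
\]
\item[{\rm(ii)}] $G^m_D(a)\ge c\,\delta(a)^{-1/2}I$.
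\end{enumerate}
\end{lemma}

Theorem \ref{thm:jets} is contained in the following proposition, in view of \eqref{eq:NG}.

\begin{proposition}\label{prop:jets}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, and for each $m$, there is $c_m>0$ such that
\begin{equation}\label{eq:lower}
G^m_\Omega(a)\ge c_m\,\delta(a)^{-1/2}I\qquad\text{for $a\in\Omega$ near $\xi$.}
\end{equation}
Moreover, \eqref{eq:gain} holds.
\end{proposition}

\begin{proof}[Proof in cases {\rm(a)} and {\rm(b)}]
Fix a small $r$ and take $D$ from Theorem \ref{thm:known}. The entries of $G^m_\Omega(a)-G^m_D(a)$ are derivatives of $K_\Omega-K_D$, so they are bounded near $\xi$. By Lemma \ref{lem:green} (ii),
\[
(1-o(1))\,G_D^m(a)\le G^m_\Omega(a)\le(1+o(1))\,G^m_D(a)\qquad\text{as }a\to\xi,
\]
in the sense of Hermitian forms. This proves \eqref{eq:lower}. Let $N^D_\alpha$ denote the minimum integrals of $D$. Inverting the inequalities and using \eqref{eq:NG}, we get $N_\alpha(a)=(1+o(1))N^D_\alpha(a)$ for every $\alpha$.

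If $f$ is the minimizer for $N_\alpha^D(a)$, then $(z_j-a_j)f$ is admissible for $N^D_{\alpha+e_j}(a)$. Since $|z_j-a_j|\le2r$ on $D$, this gives $N^D_{\alpha+e_j}(a)\le4r^2N_\alpha^D(a)$. Hence the upper limit of the quotient in \eqref{eq:gain} is at most $4r^2$. As $r$ is arbitrary, \eqref{eq:gain} follows.
\end{proof}

In case (c) the point $\xi$ may be of infinite type, and Theorem \ref{thm:known} is not available there. Instead we localize near the strongly pseudoconvex points, and use the peak function on the rest of the boundary.

\begin{proof}[Proof in case {\rm(c)}]
The bound \eqref{eq:lower} is Lemma \ref{lem:green} (ii). Fix $\alpha$, put $m=|\alpha|$, and let $a_\nu\to\xi$. Let $f_\nu$ be the minimizer for $N_\alpha(a_\nu)$, divided by its norm. Then
\begin{equation}\label{eq:orth}
\|f_\nu\|=1,\qquad f_\nu\perp\ker J^m_{a_\nu},\qquad f_\nu=O(|z-a_\nu|^m).
\end{equation}
Multiplying the minimizer by $z_j-a_{\nu,j}$, we obtain
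\begin{equation}\label{eq:ratio}
\frac{N_{\alpha+e_j}(a_\nu)}{N_\alpha(a_\nu)}\le\int_\Omega|z_j-a_{\nu,j}|^2|f_\nu|^2\,dV .
\end{equation}
After passing to a subsequence, the measures $|f_\nu|^2dV$ converge weakly to a probability measure $\mu$ on $\overline\Omega$. By \eqref{eq:ratio}, it suffices to show that $\mu$ is the point mass at $\xi$. We do this in three steps.

\medskip
\noindent\textbf{Step 1: $\mu(\Omega)=0$.} Given $f\in A^2(\Omega)$, Lemma \ref{lem:green} (i) provides $F_\nu$ with $J^m_{a_\nu}F_\nu=J^m_{a_\nu}f$ and $\|F_\nu\|\to0$. By \eqref{eq:orth}, $\langle f,f_\nu\rangle=\langle F_\nu,f_\nu\rangle\to0$. So $f_\nu\to0$ weakly, and hence uniformly on compact subsets of $\Omega$.

\medskip
\noindent\textbf{Step 2: $\mu$ is supported in $W$.} We use bounded weights with large Hessian, as in Catlin \cite{Ca84}. Let $x\in\partial\Omega\setminus W$. Choose a ball $B=B(x,3r)$ with $\xi\notin\overline B$, and a smooth defining function $\rho_0$ of $\Omega$ near $\overline B$ which is strictly plurisubharmonic there. Choose a smooth $\theta\ge0$ which vanishes on $B(x,r)$ and equals a positive constant outside $B(x,2r)$. We take $\theta$ so small in $C^2$ that the complex Hessian of $\rho_0-\theta$ is at least $c_0I$ on $\overline B$, with $c_0>0$. For large $A$, set
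\[
\lambda_A=\tfrac18\bigl(\max\{2+A(\rho_0-\theta),0\}\bigr)^3\quad\text{on }\Omega\cap B .
\]
This function vanishes outside $B(x,2r)$. Extended by zero, it is a $C^2$ plurisubharmonic function on $\Omega$ with $0\le\lambda_A\le1$. Its complex Hessian is at least $\frac38Ac_0I$ at the points of $\Omega\cap B(x,r)$ where $\rho_0\ge-1/A$.

Take $\chi\in C_c^\infty(B(x,r))$ with $0\le\chi\le1$ and $\chi=1$ near $x$, and let
\[
\varphi=\lambda_A+|z|^2+2(n+m)\log|z-a_\nu| .
\]
Let $\kappa(z)\ge1$ be the least eigenvalue of the complex Hessian of $\lambda_A+|z|^2$. We apply H\"ormander's estimate \cite[Lemma 4.4.1]{Ho}, after the usual regularization of the logarithm. It gives $u_\nu$ with $\dbar u_\nu=f_\nu\dbar\chi$ and
\[
\int_\Omega|u_\nu|^2e^{-\varphi}\,dV\le2\int_\Omega\kappa^{-1}|f_\nu|^2|\dbar\chi|^2e^{-\varphi}\,dV .
\]
For large $\nu$, the weight $e^{-\varphi}$ is bounded below on $\Omega$ and bounded above on $\Omega\cap\operatorname{supp}\chi$, by positive constants independent of $A$ and $\nu$. Therefore
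\[
\|u_\nu\|^2\le C\Bigl(\frac1A+\int_{L_A}|f_\nu|^2\,dV\Bigr),\qquad L_A=\operatorname{supp}\chi\cap\{\rho_0\le-1/A\},
\]
with $C$ independent of $A$ and $\nu$. The set $L_A$ is compact in $\Omega$, so the last integral tends to zero by Step 1.

Near $a_\nu$ the function $u_\nu$ is holomorphic, and $|u_\nu|^2|z-a_\nu|^{-2(n+m)}$ is integrable. Hence $u_\nu$ vanishes to order at least $m+1$ at $a_\nu$, and $\chi f_\nu-u_\nu\in\ker J^m_{a_\nu}$. By \eqref{eq:orth},
\[
\int_\Omega\chi|f_\nu|^2\,dV=\langle u_\nu,f_\nu\rangle\le\|u_\nu\| .
\]
Letting $\nu\to\infty$ and then $A\to\infty$, we find $\int\chi\,d\mu=0$. So $x\notin\operatorname{supp}\mu$.

\medskip
\noindent\textbf{Step 3: $\mu$ is the point mass at $\xi$.} Let $h$ be a holomorphic polynomial. Since $f_\nu$ vanishes to order $m$ at $a_\nu$, we have $(h-h(a_\nu))f_\nu\in\ker J^m_{a_\nu}$. By \eqref{eq:orth}, $\int_\Omega h|f_\nu|^2dV=h(a_\nu)$. Passing to the limit and using Step 2, we get
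\[
\int_Wh\,d\mu=h(\xi).
\]
This identity extends to all $h\in P(W)$. We apply it to the powers of a function that peaks at $\xi$. Dominated convergence gives $\mu(\{\xi\})=1$.
\end{proof}

\section{Boundary exponents and the type}\label{sec:exp}

Let $\rho$ be a local defining function at $\xi$. Recall that
\[
\Delta_1(\xi)=\sup_\gamma\frac{\operatorname{ord}_0(\rho\circ\gamma)}{\operatorname{ord}_0(\gamma-\xi)},
\]
where $\gamma$ ranges over the nonconstant germs of holomorphic maps $(\C,0)\to(\C^n,\xi)$. If the Levi form at $\xi$ has a nonzero null vector $X$, then for a suitable $Y$ the curve $\gamma(\zeta)=\xi+\zeta X+\zeta^2Y$ satisfies $\rho\circ\gamma=O(|\zeta|^3)$. Thus a pseudoconvex boundary point with $\Delta_1(\xi)\le2$ is strongly pseudoconvex.

\begin{proposition}\label{prop:exp}
Let $\Omega$ and $\xi$ be as in Theorem \ref{thm:jets}. Let $v\in\C^n$ satisfy $d\rho_\xi(v)<0$, and let $q\ge1$ be an integer. Suppose that for all multi-indices $\alpha,\beta$ there is a polynomial $Q_{\alpha\beta}$ in one variable such that
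\begin{equation}\label{eq:hyp}
(\partial^\alpha\dbar^\beta K_\Omega)(\xi+tv)=Q_{\alpha\beta}(t^{-1/q})+O(\log(1/t))\qquad\text{as }t\to0^+.
\end{equation}
Then $\Delta_1(\xi)\le2q$.
\end{proposition}

\begin{proof}
Write $a_t=\xi+tv$. Then $\delta(a_t)$ is comparable to $t$.

\medskip
\noindent\textbf{Step 1: the exponents of the minimum integrals.} Fix $\alpha$ and put $m=|\alpha|$. By \eqref{eq:hyp},
\[
G^m_\Omega(a_t)=Q(t)+O(\log(1/t)),
\]
where the entries of the matrix $Q(t)$ are polynomials in $t^{-1/q}$. Since $G^m_\Omega$ is Hermitian, we may replace $Q$ by its Hermitian part. By \eqref{eq:lower}, the error is negligible in the sense of Hermitian forms:
\[
(1-o(1))\,G^m_\Omega(a_t)\le Q(t)\le(1+o(1))\,G^m_\Omega(a_t).
\]
So $Q(t)$ is positive definite for small $t$, and \eqref{eq:NG} gives $N_\alpha(a_t)=(1+o(1))(Q(t)^{-1})_{\alpha\alpha}$. The last factor is a positive rational function of $t^{1/q}$. Hence
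\[
N_\alpha(a_t)=(b_\alpha+o(1))\,t^{\sigma_\alpha},\qquad b_\alpha>0,\quad\sigma_\alpha\in\tfrac1q\mathbb Z .
\]
By Theorem \ref{thm:jets}, $\sigma_{\alpha+e_j}>\sigma_\alpha$. Both numbers lie in $\frac1q\mathbb Z$, so $\sigma_{\alpha+e_j}\ge\sigma_\alpha+1/q$. By induction, for every $m$ and $j$,
\begin{equation}\label{eq:iterate}
N_{me_j}(a_t)\le C_m\,t^{\sigma_0+m/q}\qquad\text{for all small }t>0 .
\end{equation}

\medskip
\noindent\textbf{Step 2: testing on curves.} We test \eqref{eq:iterate} on translated curves, and let $m\to\infty$ to absorb a fixed loss. This device goes back to Catlin \cite{Ca83}.

Let $\gamma$ be a germ as above, with $s=\operatorname{ord}_0(\gamma-\xi)$. Let $L$ be a positive integer with $|\rho(\gamma(\zeta))|\le C|\zeta|^L$. We must show that $L/s\le2q$. Choose $j$ such that $\gamma_j(\zeta)-\xi_j=b\zeta^s+O(\zeta^{s+1})$ with $b\ne0$.

There is $c_1>0$ with $d\rho(v)\le-c_1$ near $\xi$. Put $R_t=c_2t^{1/L}$, where $Cc_2^L\le c_1/2$. For small $t$ and $|\zeta|\le R_t$,
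\[
\rho(\gamma(\zeta)+tv)\le C|\zeta|^L-c_1t\le-c_1t/2 .
\]
So each point $\gamma(\zeta)+tv$ with $|\zeta|\le R_t$ is the center of a ball of radius $c_3t$ contained in $\Omega\cap U$.

Let $f$ be the minimizer for $N_{me_j}(a_t)$, and set $\Phi(\zeta)=f(\gamma(\zeta)+tv)$. The mean value inequality on these balls and \eqref{eq:iterate} give
\[
\sup_{|\zeta|\le R_t}|\Phi(\zeta)|\le C't^{-n}\|f\|\le C_m'\,t^{-n+\sigma_0/2+m/(2q)} .
\]
On the other hand, $f(z)=(z_j-a_{t,j})^m+O(|z-a_t|^{m+1})$, and $\gamma(\zeta)+tv-a_t=\gamma(\zeta)-\xi=O(\zeta^s)$. Therefore $\Phi(\zeta)=b^m\zeta^{sm}+O(\zeta^{sm+1})$. By Cauchy's inequality,
\[
|b|^mc_2^{sm}\,t^{sm/L}\le C_m'\,t^{-n+\sigma_0/2+m/(2q)} .
\]
Letting $t\to0$ with $m$ fixed, we obtain
\[
\frac{sm}{L}\ge-n+\frac{\sigma_0}2+\frac m{2q}.
\]
Now divide by $m$ and let $m\to\infty$. This gives $L/s\le2q$.
\end{proof}

\section{The converse to Fefferman's theorem: Proof of Theorem \ref{thm:converse}}\label{sec:conv}

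\begin{proof}[Proof of Theorem \ref{thm:converse}]
The inclusion $\Sigma\subset W$ is the local form of Fefferman's theorem \cite{Fe,En} recalled in the introduction.

Let $\xi\in W$ be either of finite type or a peak point for $P(W)$. We claim that $\xi\in\Sigma$. Suppose instead that \eqref{eq:fef} holds near $\xi$. Every partial derivative of $K_\Omega$ is then again of the form \eqref{eq:fef}, with a larger $N$. Choose $v$ with $d\rho_\xi(v)<0$. We have $-\rho(\xi+tv)=t\,u(t)$, where $u$ is smooth and positive on some interval $[0,t_0]$. By Taylor's formula, every derivative of $K_\Omega$ at $\xi+tv$ is a polynomial in $1/t$ plus $O(\log(1/t))$. Thus \eqref{eq:hyp} holds with $q=1$. Proposition \ref{prop:exp} gives $\Delta_1(\xi)\le2$, which contradicts $\xi\in W$. This proves the claim.

If $W\neq\emptyset$, let $\xi$ be a point of $W$ farthest from the origin. The function $\exp(\sum_jz_j\bar\xi_j-|\xi|^2)$ lies in $P(W)$ and peaks at $\xi$. Hence $\Sigma\ne\emptyset$, and the first assertion of (i) follows. More generally, by Bishop's theorem \cite{Bi}, every $h\in P(W)$ attains its maximum modulus at a peak point for $P(W)$. All such points lie in $\Sigma$. So $\max_\Sigma|h|=\max_W|h|$ for every polynomial $h$, and the two polynomial hulls agree. This proves (i).

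For (ii), suppose that $\rho^3K_\Omega\in C^\infty(\overline\Omega)$. Then $\Sigma=\emptyset$, and $\Omega$ is strongly pseudoconvex by (i). In Fefferman's expansion, the function $\rho^3\psi\log(-\rho)$ is then smooth up to the boundary, so $\psi$ vanishes to infinite order there. For a strongly pseudoconvex boundary in $\C^2$, this implies local sphericity \cite{Gr,BdM}. Conversely, suppose that $\partial\Omega$ is strongly pseudoconvex and locally spherical. The infinite order vanishing of $\psi$ is a local CR invariant property \cite{Fe,Gr}, and it holds for the ball. Hence $\psi$ vanishes to infinite order along $\partial\Omega$, and $\rho^3K_\Omega\in C^\infty(\overline\Omega)$.
\end{proof}

\section{The type-degree estimate: Proof of Theorem \ref{thm:degree}}\label{sec:deg}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
For a Stein space we first resolve the singularities, as in \cite{EGX}. This does not change a neighborhood of the boundary. Nor does it change the Bergman space, since square integrable holomorphic $n$-forms extend across analytic sets. So for (i) we may assume that we are in case (a) of Theorem \ref{thm:jets}.

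Write $K=K_\Omega$, and let $x$ denote real coordinates in the chart. Among the nontrivial relations
\[
P(x,K(x))=0,\qquad P(x,Y)=\sum_{i=0}^{d'}p_i(x)Y^i,
\]
which hold in $\Omega$ near $\xi$ and have coefficients real-analytic at $\xi$, choose one with $d'$ minimal. Then $1\le d'\le d$. Shrink $U$ so that $U$ and $\Omega\cap U$ are connected and the $p_i$ are real-analytic on $U$. By minimality, the real-analytic function
\[
E(x)=p_{d'}(x)\,P_Y(x,K(x))
\]
does not vanish identically on $\Omega\cap U$. The set $\Omega\cap U$ contains an open truncated cone with vertex $\xi$, made of segments transversal to the boundary. We can therefore choose $v$ with $d\rho_\xi(v)<0$ such that $E$ does not vanish identically on a segment $\{\xi+tv:0<t<t_0\}\subset\Omega\cap U$. By analyticity, $E(\xi+tv)$ is not identically zero on any smaller interval.

The continuous function $y(t)=K(\xi+tv)$ is a root of a polynomial of degree $d'$ whose coefficients are convergent power series in $t$. By Puiseux's theorem, there is an integer $q\le d'$ such that, for small $t>0$, $y(t)$ is a meromorphic function of $t^{1/q}$. Consequently $P_Y(\xi+tv,y(t))$ is a meromorphic function of $t^{1/q}$ which is not identically zero.

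Differentiate the relation $P(x,K(x))=0$ repeatedly. Wherever $P_Y(x,K(x))\ne0$, every partial derivative of $K$ has the form
\[
\frac{R(x,K(x))}{P_Y(x,K(x))^{l}},
\]
where $l\ge0$ and $R$ is a polynomial in $Y$ with coefficients real-analytic on $U$. Hence every derivative of $K$ at $\xi+tv$ is a meromorphic function of $t^{1/q}$, with the same $q$ for all derivatives. In particular \eqref{eq:hyp} holds. Proposition \ref{prop:exp} now gives $\Delta_1(\xi)\le2q\le2d$, which proves (i).

For (ii), we use two facts from \cite[Section 3]{EXX2}, which are established there in every dimension. If a smoothly bounded pseudoconvex domain in $\C^n$ has an algebraic Bergman kernel, then its boundary is real-analytic, and its logarithmic term vanishes to infinite order at the strongly pseudoconvex points. A compact real-analytic boundary in $\C^n$ is of finite type \cite{DF78,DA82}. So (i) applies at every boundary point and gives $\Delta_1\le2d$. If $d=1$, then $\Omega$ is strongly pseudoconvex, and the last assertion follows.
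\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:green}}\label{app}

The argument below is that of Chen \cite{Ch} and Herbort \cite{He}, carried out for jets of arbitrary order; see also \cite{BZ}. Let $g=g_D(\cdot,a)$ be the pluricomplex Green function of $D$ with pole $a$. It is negative and plurisubharmonic, it is locally bounded off $a$, and $g=\log|z-a|+O(1)$ near $a$. We use two known results.

\begin{enumerate}
\item[(A)] \emph{The Donnelly--Fefferman estimate} \cite{DoF}, in the form given in \cite{Bl}. Let $\varphi$ be plurisubharmonic on $D$, and put $\tau=-\log(-g)$. Let $\omega=h\,\dbar\tau$ be a $\dbar$-closed form with $L^2_{\rm loc}$ coefficients. Then there is $u$ with $\dbar u=\omega$ and
\[
\int_D|u|^2e^{-\varphi}\,dV\le C_0\int_D|h|^2e^{-\varphi}\,dV,
\]
where $C_0$ is an absolute constant.

\item[(B)] \emph{B{\l}ocki's estimate} \cite[Theorem 5.2]{Bl}. Suppose that $D$ carries a negative plurisubharmonic function whose absolute value is comparable to $\delta^\eta$, for some $\eta>0$. Then, for $a$ near $\partial D$,
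\[
\{g\le-1\}\subset\bigl\{\delta\le C\,\delta(a)\,|\log\delta(a)|^{n/\eta}\bigr\}.
\]
By Diederich and Forn\ae ss \cite{DF77}, every smoothly bounded pseudoconvex domain in $\C^n$ carries such a function.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Let $\chi$ be a smooth function on $\mathbb R$ with $0\le\chi\le1$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Given $f\in A^2(D)$, put
\[
\omega=\dbar\bigl((\chi\circ g)f\bigr)=-f\,g\,\chi'(g)\,\dbar\tau,\qquad\varphi=2(n+m)g .
\]
The coefficients of $\omega$ are in $L^2_{\rm loc}$, because a locally bounded plurisubharmonic function has its gradient in $L^2_{\rm loc}$. The factor $\chi'(g)$ vanishes unless $-2\le g\le-1$, and $\varphi<0$. So (A) gives $u$ with $\dbar u=\omega$ and
\[
\int_D|u|^2\,dV\le\int_D|u|^2e^{-\varphi}\,dV\le C\int_{\{g\le-1\}}|f|^2\,dV,
\]
where $C$ depends only on $n$ and $m$. Near $a$ the function $u$ is holomorphic, and $e^{-\varphi}$ is comparable to $|z-a|^{-2(n+m)}$. Hence $u$ vanishes to order at least $m+1$ at $a$. The function $F=(\chi\circ g)f-u$ is therefore holomorphic, has the same $m$-jet at $a$ as $f$, and satisfies
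\[
\|F\|^2\le C'\int_{\{g\le-1\}}|f|^2\,dV .
\]
By (B), the set $\{g\le-1\}$ lies in $\{\delta\le\delta(a)^{1/2}\}$ when $a$ is close enough to $\partial D$. This proves (i).

For (ii), apply (i) to $f=\sum_{|\alpha|\le m}x_\alpha(z-a)^\alpha$. We have $\sup_D|f|\le C|x|$, and the set $\{\delta\le\delta(a)^{1/2}\}$ has volume at most $C\delta(a)^{1/2}$. So every $x$ is the jet at $a$ of some $F$ with $\|F\|^2\le C\delta(a)^{1/2}|x|^2$. Thus $G^m_D(a)$ is positive definite and $G_D^m(a)^{-1}\le C\delta(a)^{1/2}I$.
\end{proof}

\begin{thebibliography}{EXX21}

\bibitem[Ber70]{Be} S.~Bergman, \emph{The kernel function and conformal mapping}, 2nd ed., Amer. Math. Soc., 1970.

\bibitem[Bis59]{Bi} E.~Bishop, \emph{A minimal boundary for function algebras}, Pacific J. Math. \textbf{9} (1959), 629--642.

\bibitem[B{\l}o05]{Bl} Z.~B{\l}ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. \textbf{357} (2005), 2613--2625.

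\bibitem[BZ20]{BZ} Z.~B{\l}ocki and W.~Zwonek, \emph{Generalizations of the higher dimensional Suita conjecture and its relation with a problem of Wiegerinck}, J. Geom. Anal. \textbf{30} (2020), 1259--1270.

\bibitem[BSY95]{BSY} H.~P. Boas, E.~J. Straube, and J.~Yu, \emph{Boundary limits of the Bergman kernel and metric}, Michigan Math. J. \textbf{42} (1995), 449--461.

\bibitem[BdM88]{BdM} L.~Boutet de Monvel, \emph{Le noyau de Bergman en dimension 2}, S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles 1987--1988, \'Ecole Polytechnique, Exp. XXII.

\bibitem[Cat83]{Ca83} D.~Catlin, \emph{Necessary conditions for subellipticity of the $\dbar$-Neumann problem}, Ann. of Math. \textbf{117} (1983), 147--171.

\bibitem[Cat84]{Ca84} D.~Catlin, \emph{Global regularity of the $\dbar$-Neumann problem}, Proc. Sympos. Pure Math. \textbf{41} (1984), 39--49.

\bibitem[Cat89]{Ca89} D.~Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. \textbf{200} (1989), 429--466.

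\bibitem[Che99]{Ch} B.-Y. Chen, \emph{Completeness of the Bergman metric on non-smooth pseudoconvex domains}, Ann. Polon. Math. \textbf{71} (1999), 241--251.

\bibitem[D'A78]{DA78} J.~P. D'Angelo, \emph{A note on the Bergman kernel}, Duke Math. J. \textbf{45} (1978), 259--265.

\bibitem[D'A82]{DA82} J.~P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. \textbf{115} (1982), 615--637.

\bibitem[DF77]{DF77} K.~Diederich and J.~E. Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. \textbf{39} (1977), 129--141.

\bibitem[DF78]{DF78} K.~Diederich and J.~E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978), 371--384.

\bibitem[DF83]{DoF} H.~Donnelly and C.~Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

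\bibitem[EGX24]{EGX} P.~Ebenfelt, S.~Ganguly, and M.~Xiao, \emph{Local algebraicity and localization of the Bergman kernel on Stein spaces with finite type boundaries}, arXiv preprint, August 2024.

\bibitem[EXX20]{EXX1} P.~Ebenfelt, M.~Xiao, and H.~Xu, \emph{Algebraicity of the Bergman kernel}, arXiv:2007.00234.

\bibitem[EXX21]{EXX2} P.~Ebenfelt, M.~Xiao, and H.~Xu, \emph{Algebraic Bergman kernels and finite type domains in $\C^2$}, arXiv:2111.07175.

\bibitem[Eng01]{En} M.~Engli\v s, \emph{Pseudolocal estimates for $\dbar$ on general pseudoconvex domains}, Indiana Univ. Math. J. \textbf{50} (2001), 1593--1607.

\bibitem[Fef74]{Fe} C.~Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.

\bibitem[Gra87]{Gr} C.~R. Graham, \emph{Scalar boundary invariants and the Bergman kernel}, Complex Analysis II, Lecture Notes in Math. \textbf{1276}, Springer, 1987, 108--135.

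\bibitem[Her99]{He} G.~Herbort, \emph{The Bergman metric on hyperconvex domains}, Math. Z. \textbf{232} (1999), 183--196.

\bibitem[H\"or90]{Ho} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[HHL26]{HHL} C.-Y. Hsiao, X.~Huang, and X.~Li, \emph{Localization of Bergman kernels and the Cheng--Yau conjecture on real analytic pseudoconvex domains}, arXiv:2604.05542.

\bibitem[HS22]{HS} C.-Y. Hsiao and N.~Savale, \emph{Bergman--Szeg\H{o} kernel asymptotics in weakly pseudoconvex finite type cases}, J. Reine Angew. Math. \textbf{791} (2022), 173--223.

\bibitem[Kam04]{Ka} J.~Kamimoto, \emph{Newton polyhedra and the Bergman kernel}, Math. Z. \textbf{246} (2004), 405--440.

\bibitem[Qin26]{Qi} X.~Qin, \emph{Normal limits of the squeezing function and strict pseudoconvexity}, arXiv:2611.16703.

\bibitem[Ram81]{Ra} I.~P. Ramadanov, \emph{A characterization of the balls in $\C^n$ by means of the Bergman kernel}, C. R. Acad. Bulgare Sci. \textbf{34} (1981), 927--929.

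\end{thebibliography}

\end{document}
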